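\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{main-theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title[Unique continuation with supercritical coefficients]{Unique continuation and scattering \\ with supercritical coefficients in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

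\begin{document}

\begin{abstract}
We prove unique continuation from open sets, with H\"older propagation of smallness, for the operator $-(\nabla-iA)\cdot\gamma(\nabla-iA)+V$ in three dimensions, when the scalar conductivity $\gamma$ is in $W^{1,p}$ and the magnetic potential $A$ is in $L^p$ for some $p>2$. Wolff's theorem requires the scale-invariant exponent $p=3$, which is optimal for general first order terms. The threshold $2$ cannot be lowered. The electric potential may have critically-singular and $\delta$-shell components. It follows that the scattering problem is well posed at every positive energy, and that two inverse problems with partial data have unique solutions. The proof couples a Carleman estimate with the ordinary maximum principle in an induction on scales. The induction is closed by a removability theorem, which rests on the $2$-Hessian equation and a count of critical points.
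\end{abstract}

\maketitle

\section{Introduction}
This paper concerns unique continuation and point-source scattering for
\[
L=-\nabla_A\cdot\gamma\nabla_A+V,\qquad \nabla_A=\nabla-iA,\qquad V=\Div Z+W,
\]
on an open set $\Omega\subset\R^3$. The function $\gamma$ is scalar and bounded, with $\Re\gamma\geq\gamma_0>0$. For some $p>2$ we assume
\begin{equation}\label{id:class}
\gamma\in W^{1,p}_{\rm loc},\qquad A\in L^p_{\rm loc}(\Omega;\R^3),\qquad Z\in L^3_{\rm loc}(\Omega;\C^3),\qquad 0\leq W\in L^{p/2}_{\rm loc}.
\end{equation}
Caro and Garcia \cite{CG} studied the case $\gamma=1$, $A=0$, with real compactly supported potentials
\begin{equation}\label{id:shell}
V^0+\alpha\,\dd\sigma,\qquad V^0\in L^{3/2}(\R^3),\quad \alpha\in L^\infty(\Gamma),
\end{equation}
where $\sigma$ is the surface measure of a compact Lipschitz surface $\Gamma$. By the Sobolev and trace theorems, these potentials act continuously on $W^{1,3/2}$, so they are divergences of fields in $L^3_{\rm loc}$. Constants are divergences too, so an energy term can be included in $V$.

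We say that $u$ has \emph{finite energy} if $u$, $\nabla_Au$ and $W^{1/2}u$ belong to $L^2_{\rm loc}$. Then $u\in L^6_{\rm loc}$, by the diamagnetic inequality $|\nabla|u||\leq|\nabla_Au|$. Such a function is a \emph{solution} of $Lu=0$ if
\begin{equation}\label{id:weak}
\int_\Omega \gamma\nabla_Au\cdot\overline{\nabla_Av}-Z\cdot\nabla(u\overline v)+Wu\overline v=0
\end{equation}
for every compactly supported $v$ of finite energy. The middle term is integrable because $\nabla(u\overline v)=\overline v\nabla_Au+u\overline{\nabla_Av}$.

\subsection{Unique continuation}
The Fredholm alternative reduces the direct scattering problem to unique continuation, and in \cite{CG} the same Carleman estimate also serves to construct the solutions used in the inverse problem. It is therefore natural to ask how rough a medium can be before unique continuation is lost.

Scaling points to the exponent $3$, since dilations preserve the $L^3$ norms of $\nabla\gamma$ and $A$. Wolff \cite{W} proved unique continuation for first order terms with coefficients in $L^3$, and Koch and Tataru \cite{KT2} gave counterexamples in $L^p$ for every $p<3$. Our main result is that, for the operator $L$, one can go a full unit below this exponent.

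\begin{main-theorem}\label{th:UC}\sl
Let $\Omega\subset\R^3$ be open and connected, and assume \eqref{id:class} with $p>2$. For every non-empty open set $\omega\subset\Omega$ and every compact set $K\subset\Omega$ there are $C>0$ and $\vartheta\in(0,1)$ such that
\[
\|u\|_{L^2(K)}\leq C\|u\|_{L^2(\omega)}^{\vartheta}\|u\|_{L^2(\Omega)}^{1-\vartheta}
\]
for all solutions $u\in L^2(\Omega)$ of $Lu=0$. Any solution that vanishes in $\omega$ vanishes in $\Omega$.
\end{main-theorem}

No smallness is assumed, and $\gamma$ need not be continuous.

\begin{remark}
The theorem is false for every $p<2$, even with $A=0$ and $V=0$. Chen, Jiang, Liu and Tao \cite[proof of Proposition 2.2, Steps 1 and 2]{CJLT2} construct a real, uniformly elliptic $\gamma\in W^{1,p}$ and a non-zero compactly supported $w\in H^1$ that solves $\Div(\gamma\nabla w)=0$ outside a Cantor set of measure zero. The complement of that set is connected. As for the other coefficients, test functions have finite energy only if $A\in L^2_{\rm loc}$ and $W\in L^1_{\rm loc}$. We do not settle the endpoint $p=2$, and we do not treat higher dimensions.
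\end{remark}

We derive Theorem \ref{th:UC} from a maximum principle for $e^{k\cdot x}u$ that holds with a loss $e^{o(|k|)}$. We call the logarithm of the loss the \emph{defect}. Three arguments are combined to bound it.

The first is a Carleman estimate. In $\R^3$, a smoothed logarithm has a Hessian with positive trace on every plane. Adding to the weight the logarithmic potential of a power of the coefficients, we can treat any ball that carries little of their mass. The second argument uses the same logarithms to add up small defects on small balls.

Neither applies when the coefficients concentrate, with size one, along a Cantor set of dimension close to $1$. The logarithms then increase the gradient of the weight, and with it the defects that they were meant to correct. Here we use the ordinary maximum principle, which comes from the energy inequality and is not available for general first order terms. We replace the explicit weight by the largest $2$-convex function $w$ below an obstacle built from $-\log|u|$. The maximum principle prevents $w$ from having wells. A count of critical points then shows that a fixed part of the $2$-Hessian measure of $w$ lies where $\nabla w$ is bounded, and this closes the induction.

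\subsection{Direct scattering}
Suppose now that $\Omega=\R^3$, that the coefficients are real, and that $\gamma-1$, $A$, $\Div Z$ and $W$ vanish outside a compact set $E$. For $\lambda>0$ and $y\notin E$ let
\[
u_{\rm in}(x,y)=\frac{e^{i\sqrt\lambda|x-y|}}{4\pi|x-y|}.
\]
A function is \emph{outgoing} if $\partial_ru-i\sqrt\lambda\,u=o(|x|^{-1})$ uniformly at infinity.

\begin{main-theorem}\label{th:direct}\sl
Under these assumptions, for every $\lambda>0$ and $y\notin E$ there is exactly one outgoing function $u_{\rm sc}(\cdot,y)$ of finite energy with
\[
(L-\lambda)u_{\rm sc}(\cdot,y)=-(L+\Delta)u_{\rm in}(\cdot,y)\quad\text{in }\R^3.
\]
Moreover, $L$ has no positive eigenvalues.
\end{main-theorem}

For the potentials \eqref{id:shell} and large $\lambda$, existence and uniqueness are in \cite[Theorem 1]{CG}.

\subsection{Inverse problems}
A known medium of the class \eqref{id:class} cannot hide a potential, even from sources and receivers confined to a small open set.

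\begin{main-theorem}\label{th:inverse}\sl
Let $L$ be as in Theorem \ref{th:direct}, with $\gamma=1$, $A=0$ and $\Div Z=W=0$ in an open ball $\cB$. Let $V_1,V_2$ be potentials of the form \eqref{id:shell} supported in $\cB$, and let $u_{{\rm sc},j}$ be the scattered wave of $L+V_j$. Let $\omega$ be a non-empty open set disjoint from $E\cup\overline{\cB}$. If $u_{{\rm sc},1}=u_{{\rm sc},2}$ on $\omega\times\omega$ for one $\lambda>0$, then $V_1=V_2$.
\end{main-theorem}

The second application is to Calder\'on's problem. We write $\Lambda_\gamma$ for the Dirichlet-to-Neumann map of $\Div(\gamma\nabla\,\cdot\,)$.

\begin{main-theorem}\label{th:calderon}\sl
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain with connected boundary, and let $\Sigma\subset\partial\Omega$ be open and non-empty. Let $\gamma_1,\gamma_2\in W^{1,p}(\Omega)$, $p>2$, be real, uniformly elliptic and equal near $\partial\Omega$. If $\Lambda_{\gamma_1}f=\Lambda_{\gamma_2}f$ on $\Sigma$ for all $f\in H^{1/2}(\partial\Omega)$ supported in $\Sigma$, then $\gamma_1=\gamma_2$.
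\end{main-theorem}

This fails for every $p<2$, by \cite[Theorem 1.1]{CJLT2}. Theorems \ref{th:direct}--\ref{th:calderon} follow from Theorem \ref{th:UC} by standard arguments and the uniqueness results of \cite{CG,CJLT1}.

\subsection{Previous results}
In dimension $d\geq3$, unique continuation for potentials in $L^{d/2}$ is due to Jerison and Kenig \cite{JK}; see also \cite{KRS}, and \cite{Sa} for the Kato class in $\R^3$. First order terms in $L^d$ were reached in \cite{W}. That method was extended to variable metrics by Koch and Tataru \cite{KT1}, and Caro, Ervedoza and Thabouti \cite{CET} gave quantitative versions for exponents above $d$. For scalar conductivities, unique continuation was recently proved under $C^{1/2}$ regularity \cite{Ho}; neither of the classes $C^{1/2}$ and $W^{1,p}$, $2<p\leq3$, contains the other. We know of no published unique continuation theorem in $\R^3$ that covers all conductivities in $W^{1,p}$, or all magnetic potentials in $L^p$, for any $p<3$.

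For Calder\'on's problem with full data, uniqueness was proved by Caro and Rogers \cite{CR} for Lipschitz conductivities, by Haberman \cite{H} for $W^{1,3}$ conductivities in $\R^3$, and recently by Chen, Jiang, Liu and Tao \cite{CJLT1} for $W^{1,2}$ conductivities. Theorem \ref{th:UC} shows that in three dimensions unique continuation has the same threshold. The reduction used for Theorem \ref{th:calderon} goes back to Ammari and Uhlmann \cite{AU}. Local scattering data for the potentials \eqref{id:shell} were studied by Ca\~nizares \cite{Ca}.

Several ideas in the proof come from elsewhere. Weights adapted to the coefficients appear in \cite{KT1} and, in the plane, in the similarity principle. Functions that are subharmonic on every plane are studied in \cite{HL}. The envelope argument is modelled on the Alexandrov--Bakelman--Pucci estimate and its Hessian versions \cite{KuT}, and uses the $2$-convex functions of Trudinger and Wang \cite{TW}. Our removability theorem is a relative of Makarov's theorem \cite{Ma} that the harmonic measure of a planar continuum does not charge sets of dimension less than one. The use of the topology of level sets recalls Stern's work \cite{St}.

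\subsection{Outline}
Section \ref{sec:scattering} states the weighted maximum principle and deduces Theorems \ref{th:UC} and \ref{th:direct}. Section \ref{sec:inverse} treats the inverse problems. The weighted maximum principle is proved in Section \ref{sec:weighted}, and the removability theorem on which it depends in Section \ref{sec:removable}. That last section makes no reference to the equation. The appendix collects the facts about $2$-convex functions that we need.

We write $B(x,r)$ for open balls, $B_r=B(0,r)$ and $\|f\|_U=\|f\|_{L^2(U)}$. Matrices carry the operator norm. Without loss of generality, $2<p\leq3$.

\section{Unique continuation and scattering theory}\label{sec:scattering}
Only two properties of the equation will be used.

\begin{definition}\sl
Let $\kappa\geq1$. A \emph{Caccioppoli pair} on a ball $U$ consists of $u\in L^2(U)\cap W^{1,1}_{\rm loc}(U)$ and $0\leq a\in L^p(U)$ for which there are a vector field $G$ and a function $g$ in $L^2_{\rm loc}(U)$, with $\Div G\in L^1_{\rm loc}(U)$, such that
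\begin{gather}
|G|\leq g,\qquad|\nabla u-G|\leq a|u|,\qquad|\Div G|\leq ag,\label{in:system}\\
\|\chi g\|_{L^2}+\|\chi u\|_{L^6}\leq\kappa\|u\nabla\chi\|_{L^2}\label{in:cacc}
\end{gather}
for all real Lipschitz functions $\chi$ with compact support in $U$.
\end{definition}

\begin{lemma}\label{lem:pair}\sl
Every point of $\Omega$ lies in a ball $U$ on which, for some fixed $\kappa$ and $a$, every solution of $Lu=0$ gives a Caccioppoli pair $(u,a)$.
\end{lemma}
\begin{proof}
Set $G=\nabla_Au-\gamma^{-1}Zu$ and $g=|\nabla_Au|+|\gamma^{-1}Zu|+W^{1/2}|u|$. With smooth $v$, the identity \eqref{id:weak} reads
\[
\Div(\gamma G)=i\gamma A\cdot G-Z\cdot\nabla_Au+Wu\in L^1_{\rm loc}.
\]
Since $\gamma^{-1}\in H^1_{\rm loc}\cap L^\infty$, we have $\Div G=\gamma^{-1}(\Div(\gamma G)-\nabla\gamma\cdot G)$. Thus \eqref{in:system} holds with $a=C(|A|+|Z|+|\nabla\gamma|+W^{1/2})$.

Let $X=\|\chi\nabla_Au\|_{L^2}$ and $Y=\|u\nabla\chi\|_{L^2}$. Then $\|\chi u\|_{L^6}\lesssim\|\nabla|\chi u|\|_{L^2}\leq X+Y$. The real part of \eqref{id:weak} with $v=\chi^2u$ gives
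\[
\gamma_0X^2+\|\chi W^{1/2}u\|_{L^2}^2\leq2\|\gamma\|_{L^\infty}XY+C\|Z\|_{L^3(U)}(X+Y)^2.
\]
If $U$ is so small that the term in $X^2$ on the right can be absorbed, \eqref{in:cacc} follows.
\end{proof}

We need a class of pairs that is stable under M\"obius transformations. For such a transformation $T$, the conformal factor is $|T'|$.

\begin{definition}\sl
A \emph{normalized pair} is a pair $(u,a)=(u_0\circ T,\,|T'|\,a_0\circ T)$ on $B_1$, where $T$ is a M\"obius transformation with no pole in $B_2$ and $(u_0,a_0)$ is a Caccioppoli pair on $T(B_1)$.
\end{definition}

On $B_1$, the factor $|T'|$ varies by a ratio of at most $9$, and $|\nabla\log|T'||\leq2$. Put $G=(T')^t\,G_0\circ T$ and $g=|T'|\,g_0\circ T$. Then $\Div(|T'|G)=|T'|^3(\Div G_0)\circ T$. Hence a normalized pair satisfies \eqref{in:cacc} on $B_1$ with $C\kappa$ in place of $\kappa$, and
\begin{equation}\label{in:system2}
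|G|\leq g,\qquad|\nabla u-G|\leq a|u|,\qquad|\Div G|\leq(a+2)g.
\end{equation}
If $S$ is a M\"obius transformation with $S(B_2)\subset B_1$, then $(u\circ S,|S'|\,a\circ S)$ is again normalized, with the same $\kappa$.

The following is the central estimate. It is proved in Section \ref{sec:weighted}.

\begin{theorem}\label{th:weighted}\sl
Given $\eps,M>0$, there is $N_0=N_0(\eps,M,p,\kappa)$ such that
\[
\|e^{k\cdot x}u\|_{B_{1/4}}\leq e^{\eps|k|}\|e^{k\cdot x}u\|_{B_1\setminus B_{1/2}}
\]
for all normalized pairs with $\|a\|_{L^p(B_1)}\leq M$ and all $k\in\R^3$ with $|k|\geq N_0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:UC}]
Let $F$ be the closed ball of centre $-2e_3$ and radius $2$. On $F\setminus B_{1/2}$ we have $x_3\leq-|x|^2/4\leq-1/16$. Theorem \ref{th:weighted} with $k=Ne_3$ and $\eps=1/64$ gives, for normalized pairs and $N\geq N_0$,
\[
\|u\|_{B_{1/64}}\leq e^{2N}\|u\|_{B_1\setminus F}+e^{-N/32}\|u\|_{B_1}.
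\]
Optimizing in $N$, we get $\|u\|_{B_{1/64}}\leq C\|u\|_{B_1\setminus F}^{1/65}\|u\|_{B_1}^{64/65}$.

Now let $u$ solve $Lu=0$, and let $B(z,2\rho)$ lie in a ball from Lemma \ref{lem:pair}. Let $T$ be the inversion in $\partial F$ followed by a similarity that takes $F$ to $\overline{B(z,\rho)}$ and $0$ to a prescribed point $z'\in\partial B(z,\rho)$. Then
\[
T(B_1)\subset B(z,2\rho),\qquad T(B_1\setminus F)\subset B(z,\rho),\qquad T(B_{1/64})\supset B(z',2c\rho),
\]
with an absolute $c>0$. Applying the last inequality to $u\circ T$ for finitely many $z'$, we obtain
\[
\|u\|_{B(z,(1+c)\rho)}\leq C\|u\|_{B(z,\rho)}^{1/65}\|u\|_{B(z,2\rho)}^{64/65},
\]
with $C$ independent of $u$. Iteration along finitely many chains of balls from $\omega$ to $K$ proves the stated inequality. The last assertion follows by applying it in relatively compact subdomains.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:direct}]
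We prove more generally that $(L-\lambda)u=f$ has a unique outgoing solution whenever $f$ is a compactly supported functional that is bounded in the energy norm. Take a ball $U$ containing $E$ and the support of $f$. Let $\mathcal H$ be the Hilbert space of functions with $u,\nabla_Au,W^{1/2}u\in L^2(U)$. It embeds in $W^{1,1}(U)\cap L^6(U)$, and hence compactly in $L^2(U)$. Its elements are $H^1$ near $\partial U$.

Let $\mathcal N$ be the outgoing Dirichlet-to-Neumann map of the exterior of $U$; it satisfies $\Re\langle\mathcal Nu,\overline u\rangle\leq0$ \cite[Section 2.6]{N}. The problem is equivalent to the variational problem on $\mathcal H$ for the form of $L-\lambda$ minus $\langle\mathcal Nu,\overline v\rangle$. Splitting $Z$ into a bounded field and a field of small $L^3$ norm, we see that this form is coercive up to a multiple of $\|u\|_U^2$. So the Fredholm alternative applies.

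If $f=0$, the imaginary part of the equation tested with $u$ gives $\Im\int_{\partial U}\overline u\,\partial_ru=0$. By Rellich's lemma \cite{CK}, $u$ vanishes outside $U$, and by Theorem \ref{th:UC} it vanishes everywhere. A solution of $(L-\lambda)u=0$ in $L^2(\R^3)$ vanishes for the same two reasons.
\end{proof}

\section{Inverse problems}\label{sec:inverse}
We use the following result from \cite[Section 3]{CG}. Let $V_1,V_2$ be of the form \eqref{id:shell} and supported in a ball $\cB$. If
\begin{equation}\label{id:orth}
\langle(V_1-V_2)v_1,v_2\rangle=0
\end{equation}
for all $v_j\in H^1(\cB)$ with $(\Delta+\lambda-V_j)v_j=0$ in $\cB$, then $V_1=V_2$. The lower bound on $\lambda$ in \cite{CG} concerns the direct problem and plays no role in this step.

\begin{proof}[Proof of Theorem \ref{th:inverse}]
Let $R_j$ be the outgoing solution operator of $L+V_j-\lambda$, and let $R_j^t$ be the one with $A$ replaced by $-A$. Green's formula and the radiation condition give $\langle f',R_jf\rangle=\langle f,R_j^tf'\rangle$. For $f\in C_0^\infty(\omega)$ we have $R_jf=\int(u_{\rm in}+u_{{\rm sc},j})(\cdot,y)f(y)\,\dd y$, so $R_1f=R_2f$ in $\omega$. Since $R_1f-R_2f=R_2(V_2-V_1)R_1f$, it follows that
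\[
\langle(V_1-V_2)R_1f,R_2^tf'\rangle=0,\qquad f,f'\in C_0^\infty(\omega).
\]

Choose a ball $\cB'\Subset\cB$ containing the supports of $V_1$ and $V_2$. Suppose that $\ell\in H^{-1}(\R^3)$ is supported in $\overline{\cB'}$ and annihilates every $R_1f$. Then $z=R_1^t\ell$ vanishes in $\omega$, and hence outside $\overline{\cB'}$ by Theorem \ref{th:UC}. Thus $\ell=(-\Delta+V_1-\lambda)z$ with $z$ compactly supported in $\cB$, and $\ell$ annihilates every $v_1$ as above. By the Hahn--Banach theorem, $v_1$ is a limit in $H^1(\cB')$ of functions $R_1f$. Likewise $v_2$ is a limit of functions $R_2^tf'$. This proves \eqref{id:orth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:calderon}]
Let $U\subset\Omega$ be a connected collar of $\partial\Omega$ on which $\gamma_1=\gamma_2$. Extend $\gamma_1$ to a uniformly elliptic function in $W^{1,p}_{\rm loc}(\R^3)$. Suppose that $f\in H^{1/2}(\partial\Omega)$ and that $(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})f$ vanishes on $\Sigma$. The difference of the two solutions with trace $f$, extended by zero, solves the $\gamma_1$-equation in the union of $U$ and a small ball centred on $\Sigma$. By Theorem \ref{th:UC} it vanishes in $U$. Hence $(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})f=0$ on all of $\partial\Omega$.

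This applies to every $f$ supported in $\Sigma$. By the symmetry of $\Lambda_{\gamma_j}$ it then applies to every $f$, so $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$. Finally, \cite[Theorem 1.2]{CJLT1} states that the full Dirichlet-to-Neumann map of a bounded Lipschitz domain determines a real, uniformly elliptic conductivity in $W^{1,2}$.
\end{proof}

\section{Weighted maximum principles}\label{sec:weighted}
In this section constants may depend on $p$ and $\kappa$. For a smooth real function $\phi$, let $\cL\phi$ be the sum of the two smallest eigenvalues of $D^2\phi$. It is the least trace of $D^2\phi$ on a plane, so $\cL(\phi+\psi)\geq\cL\phi+\cL\psi$.

\begin{definition}\sl
A real function $\phi\in C^\infty(\overline{B_1})$ is a \emph{weight of frequency} $N\geq2$ if
\[
|\nabla\phi(0)|=N,\qquad|D^2\phi|\leq N/10,\qquad\cL\phi\geq N^{-1/2}|D^3\phi|.
\]
For a normalized pair $(u,a)$, the \emph{defect} $\cD(u,\phi)$ is the least $D\in[-\infty,\infty)$ such that $\|e^\phi u\|_{B_{1/4}}\leq e^D\|e^\phi u\|_{B_1\setminus B_{1/2}}$.
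\end{definition}

By \eqref{in:cacc} we have $\|u\|_{B_{1/2}}\leq C\|u\|_{B_1\setminus B_{1/2}}$, and therefore
\begin{equation}\label{in:trivial}
\cD(u,\phi)\leq C+3N.
\end{equation}

Weights will be modified with the kernels
\[
K_s(x)=\log(s+R_s(x)),\qquad R_s(x)=(s^2+|x|^2)^{1/2},\qquad s>0.
\]
As a function of $r=|x|$, the kernel satisfies $rK_s'=1-s/R_s$. Hence $K_s''+K_s'/r=sR_s^{-3}$ and $2K_s'/r=2/(R_s(R_s+s))\geq sR_s^{-3}$. With homogeneity this gives
\begin{equation}\label{in:kernel}
\cL K_s=sR_s^{-3},\qquad|D^jK_s|\leq CR_s^{-j}\quad(j=1,2,3).
\end{equation}

\subsection{A Carleman estimate}
The next lemma is the usual commutator computation, with the errors kept pointwise.

\begin{lemma}\label{lem:carleman}\sl
There is an absolute constant $C_*$ such that, if $\phi$ is smooth and $N/2\leq|\nabla\phi|\leq2N$ on $B_1$, then for $w\in C_0^\infty(B_1)$
\[
\int(2\cL\phi-C_*E_\phi)\big(|\nabla w|^2+|\nabla\phi|^2|w|^2\big)\leq\|e^\phi\Delta(e^{-\phi}w)\|_{L^2}^2,
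\]
where $E_\phi=N^{-1}|D^3\phi|+N^{-2}|D^2\phi|^2$.
\end{lemma}
\begin{proof}
We may take $w$ real. Write $Q=D^2\phi$, $n=\nabla\phi/|\nabla\phi|$ and $\mathrm e=|\nabla w|^2+|\nabla\phi|^2w^2$. We have $e^\phi\Delta e^{-\phi}=P_1-P_2$, with $P_1=\Delta+|\nabla\phi|^2$ and $P_2=2\nabla\phi\cdot\nabla+\Delta\phi$. Integration by parts gives
\[
-2\int P_1w\,P_2w=\int4Q(\nabla w,\nabla w)+4Q(\nabla\phi,\nabla\phi)w^2+2w\nabla w\cdot\nabla\Delta\phi.
\]
The last integrand is $O(E_\phi\mathrm e)$. For $\eta\perp n$ we have $Q(\eta,\eta)\geq(\cL\phi-Q(n,n))|\eta|^2$. So, with $b=\frac12\cL\phi-Q(n,n)$,
\[
Q(\nabla w,\nabla w)+Q(\nabla\phi,\nabla\phi)w^2\geq\tfrac12(\cL\phi)\mathrm e+b\big(|\nabla w|^2-|\nabla\phi|^2w^2\big)-C|Q||\partial_nw||\nabla w|.
\]
The function $b$ is Lipschitz, with $|b|\leq C|Q|$ and $|\nabla b|\leq CNE_\phi$. The integral of the middle term equals $-\int bwP_1w-\int w\nabla b\cdot\nabla w$, whose modulus is at most $\frac14\|P_1w\|_{L^2}^2+C\int E_\phi\mathrm e$. Since $N|\partial_nw|\leq C(|P_2w|+|Q||w|)$, the last term has modulus at most $\frac14|P_2w|^2+CE_\phi\mathrm e$. Adding $\|P_1w\|_{L^2}^2+\|P_2w\|_{L^2}^2$ completes the proof.
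\end{proof}

\begin{lemma}\label{lem:base}\sl
There are $m_0\in(0,1]$ and $C_0\geq1$ such that $\cD(u,\phi)\leq C_0\log N$ for every weight of frequency $N$ and every normalized pair with $N\int_{B_1}a^p\leq m_0$.
\end{lemma}
\begin{proof}
By \eqref{in:trivial} we may assume that $N$ is large. For $x\in B_{7/8}$ and $j=1,2,3$ put
\[
[f]_j(x)=\Big(N^3\int_{B(x,j/N)}|f|^2\Big)^{1/2},\qquad b=[a+2]_2.
\]
Since $a^2\leq1+a^p$,
\begin{equation}\label{in:b}
1\leq b(x)^2\leq C+CN^3\int_{B(x,2/N)}a^p\leq CN^2.
\end{equation}
By \eqref{in:cacc}, $[g]_2\leq CN[u]_3$, and the $L^6$ average of $u$ on $B(x,2/N)$ is at most $C[u]_3$. By \eqref{in:system2} and \eqref{in:b}, the $L^1$ average of $\nabla u$ on that ball is at most $CN[u]_3$.

Let $v$ be a mollification of $u$ at scale $\eps/N$, with $0<\eps<1$. The $L^1$ average of $u-v$ on $B(x,1/N)$ is at most $C\eps[u]_3$. Interpolating with $L^6$, and using $\Delta u=\Div G+\Div(\nabla u-G)$, we obtain
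\begin{equation}\label{in:moll}
[u-v]_1\leq C\eps^{2/5}[u]_3,\qquad|v|+|\nabla v|+|\Delta v|\leq C_\eps Nb[u]_3.
\end{equation}

Let $\ell,\Lambda\geq1$ be constants to be chosen. Set $s=\ell/N$, $m_0=1/\Lambda$ and $\dd\mu=\Lambda Na^p\mathbf 1_{B_1}\dd x$, so that $\mu$ has mass at most $1$. Define
\[
\psi=K_s*\mu,\qquad H=sR_s^{-3}*\mu,\qquad\tilde\phi=\phi+\psi+\Lambda|x|^2.
\]
By \eqref{in:kernel} and the Cauchy--Schwarz inequality,
\[
\cL\psi\geq H,\qquad|\nabla\psi|\leq CN/\ell,\qquad|D^3\psi|\leq CNH/\ell,\qquad|D^2\psi|^2\leq CN^2H/\ell^2.
\]
Fix a large absolute constant $\ell$. For large $\Lambda$ and $N\geq N(\Lambda)$, we then have $N/2\leq|\nabla\tilde\phi|\leq2N$ and $C_*E_{\tilde\phi}\leq\cL\phi+H+\Lambda$. Hence
\[
2\cL\tilde\phi-C_*E_{\tilde\phi}\geq H+\Lambda\geq c\Lambda b^2\quad\text{on }B_{7/8},
\]
where the last step uses \eqref{in:b}.

The function $\varrho=(H+\Lambda)e^{2\tilde\phi}$ changes by at most an absolute factor over distances $3/N$. Apply Lemma \ref{lem:carleman} to $w=e^{\tilde\phi}\chi v$, where $\chi\in C_0^\infty(B_{7/8})$ equals $1$ on $B_{3/4}$. With \eqref{in:moll} and Fubini's theorem, this gives
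\[
\int_{B_{3/4}}\varrho|v|^2\leq C_\eps\int_{B_{7/8}}e^{2\tilde\phi}b^2[u]_3^2\leq\frac{C_\eps}{\Lambda}\int_{B_1}\varrho|u|^2.
\]
In the same way, $\int_{B_{3/4}}\varrho|u-v|^2\leq C\eps^{4/5}\int_{B_1}\varrho|u|^2$. Choose first $\eps$ and then $\Lambda$ so that $\int_{B_{3/4}}\varrho|u|^2\leq\frac12\int_{B_1}\varrho|u|^2$. Then
\[
\int_{B_{3/4}}\varrho|u|^2\leq\int_{B_1\setminus B_{3/4}}\varrho|u|^2.
\]
The lemma follows, since $1\leq H+\Lambda\leq2N^2$ and $\tilde\phi-\phi$ oscillates by $O(\log N)$ on $B_1$.
\end{proof}

\subsection{Passing from small balls to the unit ball}
Fix $q\in(2,p)$, and put $\theta=q/p<1$ and $\beta=q-2>0$. We aim at the estimate
\begin{equation}\label{in:induction}
\cD(u,\phi)\leq C_0\log N+C_1N\|a\|_{L^p(B_1)}^q.
\end{equation}
Let $\mathbf I(C_1,N')$ be the statement that \eqref{in:induction} holds for all normalized pairs and all weights of frequency $N\leq N'$. Rescaling $B(y,r)$ to $B_1$ replaces $a$ by $a_{y,r}=ra(y+r\,\cdot)$, and
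\begin{equation}\label{id:scaling}
r\|a_{y,r}\|_{L^p(B_1)}^q=r^\beta(r^3)^{1-\theta}\Big(\int_{B(y,r)}a^p\Big)^\theta.
\end{equation}
The gain $r^\beta$ is what the hypothesis $p>2$ provides.

\begin{lemma}\label{lem:small}\sl
There are $\delta_0,N_1,C_2>0$ with the following property. Suppose that $C_1\geq C_2$, $N\geq N_1$ and $\mathbf I(C_1,N/2)$ holds. Then \eqref{in:induction} holds at frequency $N$ for all normalized pairs with $\delta:=C_1\|a\|_{L^p(B_1)}^q\leq\delta_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:base} we may assume $N\int a^p>m_0$, so that
\begin{equation}\label{in:lower}
N\delta\geq C_1m_0^\theta N^{1-\theta}.
\end{equation}
Let $0<r\leq1/4$, and let $\{x_i\}$ be a maximal $r/4$-separated subset of $\overline{B_{1/2}}$. There are $O(r^{-3})$ points, and the balls $B(x_i,r)$ have bounded overlap. Put
\[
D_i=C_0\log N+2C_1Nr\|a_{x_i,r}\|_{L^p(B_1)}^q,\qquad\psi=400\sum_iD_iK_r(\cdot-x_i).
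\]
By \eqref{id:scaling} and H\"older's inequality, $\sum D_i\leq Cr^{-3}\log N+Cr^\beta N\delta$. The oscillation of $\psi$ on $B_1$ is at most $C\log(1/r)\sum D_i$. Fix $r$ small, and then $C_2$ large. By \eqref{in:lower} we can arrange that
\begin{equation}\label{in:osc}
\sum_iD_i\leq N\delta,\qquad\operatorname{osc}_{B_1}\psi\leq N\delta.
\end{equation}

We claim that $\phi_i(y)=(\phi+\psi)(x_i+ry)-16D_i|y|^2$ is a weight. By \eqref{in:kernel} and \eqref{in:osc}, $r|\nabla\psi|+r^2|D^2\psi|\leq CN\delta_0$. So if $\delta_0$ is small compared with $r$, then
\[
N_i:=|\nabla\phi_i(0)|\in[Nr/2,2Nr],\qquad|D^2\phi_i|\leq r^2N/10+CN\delta_0\leq N_i/10.
\]
Let $H=400\sum_jD_jrR_r^{-3}(\cdot-x_j)$. Then $\cL\psi\geq H$ and $r|D^3\psi|\leq CH$, and $r^2H\geq128D_i$ on $B(x_i,r)$. For large $N$ we conclude that
\[
\cL\phi_i\geq r^2\cL\phi+\tfrac12r^2H\geq N_i^{-1/2}r^3\big(|D^3\phi|+|D^3\psi|\big)\geq N_i^{-1/2}|D^3\phi_i|.
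\]

Since $2\leq N_i\leq N/2$, the hypothesis gives $\cD(u(x_i+r\,\cdot),\phi_i)\leq D_i$. Restoring the quadratic term, we find
\[
\|e^{\phi+\psi}u\|_{B(x_i,r/4)}\leq e^{-2D_i}\|e^{\phi+\psi}u\|_{B(x_i,r)}\leq N^{-2}\|e^{\phi+\psi}u\|_{B(x_i,r)}.
\]
Squaring, summing and absorbing yields $\|e^{\phi+\psi}u\|_{B_{1/2}}\leq\|e^{\phi+\psi}u\|_{B_1\setminus B_{1/2}}$. By \eqref{in:osc}, $\cD(u,\phi)\leq N\delta$.
\end{proof}

When $\delta$ is not small, we pass to a limit and use Section \ref{sec:removable}.

\begin{lemma}\label{lem:large}\sl
Let $(u_j,a_j)$ be normalized pairs, and let $\phi_j$ be weights of frequencies $N_j\to\infty$. Suppose that $\mathbf I(\Lambda_j,N_j/2)$ holds and that $\Lambda_j\|a_j\|_{L^p(B_1)}^q$ is bounded. Then $\limsup N_j^{-1}\cD(u_j,\phi_j)\leq0$.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, $\cD(u_j,\phi_j)\geq\delta N_j$ with $0<\delta\leq1$. Normalize so that $\phi_j(0)=0$ and $\|e^{\phi_j}u_j\|_{B_1}=1$. Passing to a further subsequence, $\phi_j/N_j\to\varphi$ uniformly, and $\Lambda_j^{1/\theta}a_j^p\,\dd x$ converges weakly to a finite measure $\nu_0$ on $\overline{B_1}$. Define
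\[
\Phi_0(x)=\lim_{\rho\to0}\limsup_{j\to\infty}N_j^{-1}\log\|u_j\|_{B(x,\rho)},\qquad x\in B_1.
\]
This function is upper semicontinuous and bounded above. For continuous $f$ and open $U\Subset B_1$, a finite covering gives
\begin{equation}\label{in:laplace}
\sup_U(\Phi_0+f)\leq\limsup_{j\to\infty}N_j^{-1}\log\|e^{N_jf}u_j\|_U\leq\max_{\overline U}(\Phi_0+f).
\end{equation}
Thus $\Phi_0+\varphi$ has maximum $0$ on $\overline{B_{1/2}}$, and is at most $-\delta$ on $B_1\setminus\overline{B_{1/2}}$. Fix a large $j$ and set $f=\phi_j/N_j+\delta|x|^2/4$. Then $\Phi_0+f$ attains its maximum over $B_1$ at some $x_0\in\overline{B_{1/2}}$. There $k=\nabla f(x_0)\neq0$ and $\cL f(x_0)>0$.

We make $f$ convex at $x_0$ by a conformal change of variables. For $b\in\R^3$, the M\"obius transformation
\[
S(x)=x_0+\frac{x+|x|^2b}{1+2b\cdot x+|b|^2|x|^2}
\]
satisfies $D^2(f\circ S)(0)=Q+2(k\cdot b)I-2(b\otimes k+k\otimes b)$, where $Q=D^2f(x_0)$. Use coordinates in which $k=|k|e_3$, and let $Q'$ be the upper left $2\times2$ block of $Q$. Choose $b_1,b_2$ to cancel the entries $(1,3)$ and $(2,3)$. The two remaining blocks are $Q'+cI$ and $Q_{33}-c$, with $c=2|k|b_3$. Since $Q_{33}+\lambda_{\min}(Q')\geq\cL f(x_0)>0$, both are positive for a suitable $c$. Hence $\Phi_0\circ S+k\cdot x$ has a strict local maximum at $0$. Composing $S$ with a dilation and rescaling $k$, we may assume that $S(\overline{B_3})\subset B_1$ and that $\Phi=\Phi_0\circ S$ satisfies
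\[
\Phi(x)+k\cdot x<\Phi(0),\qquad x\in\overline{B_2}\setminus\{0\}.
\]

It remains to check that $\Phi$ satisfies the hypotheses of Theorem \ref{th:removable}, which excludes this. Given an open set $U\Subset B_1$, use \eqref{in:cacc} with $\chi=1$ on $U$ and $\nabla\chi$ supported in a small neighbourhood of $\partial U$. Then \eqref{in:laplace} gives $\sup_U\Phi_0\leq\max_{\partial U}\Phi_0$, and (a) follows.

Let $y,r,\phi$ be as in (b). Let $\phi^\eps$ be a mollification of $\phi$ at scale $\eps$, plus $\eps|x|^2$, so that $\cL\phi^\eps\geq4\eps$. For small fixed $\eps$ and large $j$, the function $N_j\phi^\eps(y+r\,\cdot)$ is a weight of frequency $N_jr|\nabla\phi^\eps(y)|\leq N_j/2$. Apply $\mathbf I(\Lambda_j,N_j/2)$ to this weight and to the pull-back of $(u_j,a_j)$ by $x\mapsto S(y+rx)$. Divide by $N_j$, let $j\to\infty$, and then let $\eps\to0$. By \eqref{in:laplace}, \eqref{id:scaling} and the inequality $(r^3)^{1-\theta}m^\theta\leq r^3+m$, we obtain (b) with $\nu(F)=C(|F|+\nu_0(S(F)))$.
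\end{proof}

\subsection{The induction}
\begin{proposition}\label{prop:induction}\sl
There is $C_1$ such that \eqref{in:induction} holds for all normalized pairs and all weights.
\end{proposition}
\begin{proof}
Suppose that \eqref{in:induction} fails with $C_1=j$ for every positive integer $j$. Choose a counterexample $(u_j,a_j,\phi_j)$ whose frequency $N_j$ is less than twice the infimum of the frequencies of counterexamples. Then $\mathbf I(j,N_j/2)$ holds. Put $\delta_j=j\|a_j\|_{L^p(B_1)}^q$. By Lemma \ref{lem:base} and \eqref{in:trivial},
\[
jm_0^\theta N_j^{1-\theta}\leq N_j\delta_j\leq\cD(u_j,\phi_j)\leq C+3N_j.
\]
So $N_j\to\infty$ and $\delta_j$ is bounded. By Lemma \ref{lem:small}, $\delta_j>\delta_0$ for large $j$. Thus $\cD(u_j,\phi_j)\geq\delta_0N_j$, which contradicts Lemma \ref{lem:large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weighted}]
The function $k\cdot x$ is a weight of frequency $|k|$. By Proposition \ref{prop:induction}, Lemma \ref{lem:large} applies with $\Lambda_j=C_1$ to any sequence with $\|a_j\|_{L^p(B_1)}\leq M$ and $|k_j|\to\infty$. So no such sequence can violate the stated inequality for all $j$.
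\end{proof}

\section{A removability theorem}\label{sec:removable}
We write $\sigma_2[w]$ for the second elementary symmetric function of the eigenvalues of $D^2w$. A smooth function is \emph{$2$-convex} if $\Delta w\geq0$ and $\sigma_2[w]\geq0$; in $\R^3$ this implies $\cL w\geq0$. The appendix gives the definition for continuous functions, and the properties of the largest $2$-convex minorant $P\Theta$ of a function $\Theta$.

\begin{theorem}\label{th:removable}\sl
Let $\Phi:\overline{B_2}\to[-\infty,\infty)$ be upper semicontinuous, let $\nu$ be a finite measure on $\overline{B_2}$, and let $\beta>0$. Assume the following.
\begin{itemize}
\item[(a)] $\sup_U\Phi\leq\max_{\partial U}\Phi$ for every non-empty open set $U\Subset B_2$.
\item[(b)] Let $y\in B_1$ and $0<r\leq1/2$. Let $\phi\in C^{1,1}(\R^3)$ be $2$-convex, and suppose that $\xi=\nabla\phi(y)$ satisfies $0<r|\xi|\leq1/4$ and $|D^2\phi|\leq|\xi|/(20r)$. Then
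\[
(\Phi+\phi)(y)\leq\max_{r/2\leq|x-y|\leq r}(\Phi+\phi)(x)+|\xi|\,r^\beta\,\nu\big(\overline{B(y,r)}\big).
\]
\end{itemize}
Then there is no $k\neq0$ such that $\Phi(x)+k\cdot x<\Phi(0)$ for all $x\in\overline{B_2}\setminus\{0\}$.
\end{theorem}

Suppose that such a $k$ exists, and normalize $\Phi(0)=0$. Choose $0<b\leq|k|/4$ with $\Phi+k\cdot x\leq-3b$ on $\overline{B_2}\setminus B_{1/4}$. Below, $h>0$ is a small parameter, and the constants do not depend on it.

\subsection{The envelope}
Fix a smooth convex function $F$ on $[0,\infty)$ with $F=1$ on $[0,1]$, $F''>0$ on $(1,2)$, and $F(r)=r-100$ for $r\geq102$. Set
\[
w_0(x)=k\cdot x+bF(|x|),\qquad\Psi(x)=\min_{y\in\overline{B_2}}\Big(-\Phi(y)+\frac{|x-y|^2}{2h}\Big).
\]
The function $w_0$ is convex, $|\nabla w_0-k|\leq|k|/4$, and $w_0$ is affine on $B_1$. For small $h$ we have $\Psi(0)\leq0$, $\Psi\geq k\cdot x-b$ on $B_1$, and $\Psi\geq k\cdot x+2b$ on $B_1\setminus B_{1/2}$.

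Let $\Theta=\min(w_0,\Psi)$ on $B_1$, and $\Theta=w_0$ elsewhere. Then $\Theta=w_0$ outside $B_{1/2}$, $\Theta$ is Lipschitz, and $D^2\Theta\leq I/h$. It has the convex minorant $k\cdot x+b\max(|x|-100,-1)$, which equals $w_0$ outside $B_{102}$. By Lemma \ref{lem:envelope}, the function $w=P\Theta$ satisfies
\[
|D^2w|\leq1/h,\qquad\cU:=\{w<w_0\}\subset B_{102}.
\]
Almost everywhere outside $\cU$, the first and second derivatives of $w$ and $w_0$ agree. On $\cU$, the measure $\sigma_2[w]\,\dd x$ is carried by the contact set $\cU\cap\{w=\Theta\}\subset B_{1/2}$.

\begin{lemma}\label{lem:mass}\sl
We have $M:=\int_{\cU}\sigma_2[w]=\int_{\cU}\sigma_2[w_0]\geq\int_{B_2}\sigma_2[w_0]>0$.
\end{lemma}
\begin{proof}
The equality follows from Lemma \ref{lem:null} with $H=1$, after mollification. The function $w-k\cdot x$ is at most $0$ at the origin and at most $2b$ on $\partial B_{100}$. Since $\sigma_2[|x|^{1/4}]<0$ for $x\neq0$, the function $w-k\cdot x-2b(|x|/100)^{1/4}$ has no local maximum away from the origin. So it is non-positive on $B_{100}$. On $B_2$ this gives $w-k\cdot x<b$, that is, $B_2\subset\cU$.
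\end{proof}

\begin{lemma}\label{lem:wells}\sl
If $U\subset\R^3$ is bounded and open, and $w\geq s$ on $\partial U$, then $w\geq s$ in $U$.
\end{lemma}
\begin{proof}
We first show that $\Theta\geq s$ in $U$. Since $w_0$ increases in the direction $k$, we have $w_0\geq s$ in $U$. So $U'=U\cap\{\Theta<s\}$ lies in $B_{1/2}$, with $\Psi<s$ on $U'$ and $\Psi\geq s$ on $\partial U'$. Suppose that $x\in U'$. Let $y$ be a minimizer for $\Psi(x)$, and put $z=x-y$. As $\Psi(x)<w_0(x)$, we have $|z|\leq Ch^{1/2}$. By (a), applied to $U'-z$, there is $x'\in\partial U'$ with $\Phi(x'-z)\geq\Phi(y)$. Then $\Psi(x')\leq\Psi(x)<s$, a contradiction.

Hence the function equal to $\max(w,s)$ in $U$, and to $w$ elsewhere, is a $2$-convex minorant of $\Theta$. By maximality it equals $w$.
\end{proof}

\subsection{An upper bound where the gradient is bounded}
\begin{lemma}\label{lem:upper}\sl
For $0<t\leq4|k|$,
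\[
\int_{\cU\cap\{|\nabla w|\leq t\}}\sigma_2[w]\leq Ct^2(th)^\beta.
\]
\end{lemma}
\begin{proof}
Let $x_0\in\cU$ be a contact point with $t/2<|\nabla w(x_0)|\leq t$, and put $\rho=th/2000$. Fix $\zeta\in C_0^\infty(B_2)$ with $\zeta\geq0$, $D^2\zeta\leq I$, and $\zeta=c_0>0$ on $B_1$. Define
\[
\tilde w=P\Big(w+\frac{\rho^2}{h}\,\zeta\Big(\frac{\cdot-x_0}{\rho}\Big)\Big),\qquad d=\max(\tilde w-\Theta)\geq0.
\]
Then $|D^2\tilde w|\leq2/h$, and $\tilde w=w$ outside $B(x_0,2\rho)$. It follows that $t/4\leq|\nabla\tilde w|\leq2t$ in this ball. Since $\tilde w-d$ is a $2$-convex minorant of $\Theta$, we also have $w\leq\tilde w\leq w+d$. We claim that
\begin{equation}\label{in:d}
d\leq Ct(th)^\beta\nu(B(x_0,3th)).
\end{equation}

Suppose that $d>0$. The maximum is then attained at some $x_1\in B(x_0,2\rho)$. In this ball $\tilde w\leq w_0$, because $\tilde w$ is subharmonic and $w_0$ is affine. So $\Theta(x_1)=\Psi(x_1)$; let $y_1$ be a minimizer for $\Psi(x_1)$. For $x\in B_1$ and $y\in\overline{B_2}$,
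\[
\Phi(y)+\tilde w(x)-\frac{|x-y|^2}{2h}\leq\tilde w(x)-\Theta(x).
\]
The right side is at most $d$, and it is at most $0$ outside $B(x_0,2\rho)$. The left side equals $d$ at $(x_1,y_1)$. Differentiating in $x$ at that point gives $z:=x_1-y_1=h\nabla\tilde w(x_1)$, so $|z|\leq2th$. Taking $x=y+z$, we see that $\Phi+\tilde w(\cdot+z)$ at $y_1$ exceeds by at least $d$ all its values on $\{4\rho\leq|y-y_1|\leq8\rho\}$. For small $h$, hypothesis (b) applies with $\phi=\tilde w(\cdot+z)$ and $r=8\rho$, since $2/h\leq(t/4)/(20r)$. This proves \eqref{in:d}.

Next we show that
\begin{equation}\label{in:localmass}
\int_{B(x_0,\rho/2)}\sigma_2[w]\leq Cd\rho/h\leq Ctd.
\end{equation}
If $d\geq c_0\rho^2/h$, this follows from $|D^2w|\leq1/h$. Otherwise $\tilde w$ lies strictly below its obstacle on $B(x_0,\rho)$, so $\sigma_2[\tilde w]=0$ almost everywhere there. The matrix $\mathcal T=\Delta(w+\tilde w)I-D^2(w+\tilde w)$ is divergence free, and $\sigma_2[w]-\sigma_2[\tilde w]=\frac12\tr(\mathcal TD^2(w-\tilde w))$. Let $\chi\geq0$ be a standard cut-off supported in $B(x_0,\rho)$ and equal to $1$ on $B(x_0,\rho/2)$. Two integrations by parts give
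\[
\int\chi\,\sigma_2[w]=\frac12\int(w-\tilde w)\tr(\mathcal TD^2\chi)\leq Cd\rho/h.
\]

Cover the contact points with $t/2<|\nabla w|\leq t$ by balls $B(x_0,\rho/2)$ with $\rho/2$-separated centres. The balls $B(x_0,3th)$ have bounded overlap. So \eqref{in:d} and \eqref{in:localmass} bound the integral over $\cU\cap\{t/2<|\nabla w|\leq t\}$ by $Ct^2(th)^\beta$. Now sum over $t,t/2,t/4,\dots$, and note that $D^2w=0$ almost everywhere on $\{\nabla w=0\}$.
\end{proof}

\subsection{A lower bound from the absence of wells}
In the next statement the integrand is taken to be zero where $\nabla w=0$.

\begin{lemma}\label{lem:morse}\sl
We have $\displaystyle\int_{\cU}\frac{\sigma_2[w]}{|\nabla w|}\geq\int_{\cU}\frac{\sigma_2[w_0]}{|\nabla w_0|}$.
\end{lemma}
\begin{proof}
Let $0<t\leq|k|/4$. Let $v$ and $v_0$ be the mollifications of $w$ and $w_0$ at a scale $\eps<1$ so small that $|v-w|\leq t$. Then $v$ is $2$-convex, and it equals the convex function $v_0$ outside $B_{103}$.

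Let $\xi$ be a regular value of $\nabla v$ with $|\xi|\leq t$, and put $f=v-\xi\cdot x$. This is a Morse function, and $|\nabla f-k|\leq|k|/2$ outside $B_{103}$. Since $\cL f\geq0$, its critical points are local minima or saddles of index one. The map $\nabla f$ has degree zero on large spheres, so there are equally many of each kind; call this number $n(\xi)$. Put
\[
J(\xi)=\sum_{\rm minima}f-\sum_{\rm saddles}f.
\]
We claim that
\begin{equation}\label{in:J}
J(\xi)\geq-Ct\,n(\xi).
\end{equation}

Let $n_0(s)$ and $n_1(s)$ count the minima and saddles below a regular level $s$, so that $-J(\xi)=\int(n_0(s)-n_1(s))\,\dd s$. The integrand vanishes above the highest critical value, so we need only consider $s\leq C$. For large $T$, the set $\{f<-T\}$ is convex. The gradient of $f$ is bounded, and bounded away from zero off a compact set, so Morse theory applies \cite{P}. Up to homotopy, $\{f<s\}$ is obtained from $\{f<-T\}$ by attaching $n_0(s)$ points and $n_1(s)$ arcs. Hence it has at least $n_0(s)-n_1(s)$ components that do not meet $\{f<-T\}$.

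Let $U$ be such a component, and let $x\in U$. The ray from $x$ in the direction $-k$ must meet $B_{103}$, for otherwise $f$ would decrease to $-\infty$ along it. Since $f(x)\leq C$, this confines $U$ to a fixed ball, on which $|f-w|\leq Ct$. As $f=s$ on $\partial U$, Lemma \ref{lem:wells} gives $f\geq s-Ct$ in $U$. Thus $U$ contains a local minimum with value in $[s-Ct,s)$. It follows that $n_0(s)-n_1(s)$ is at most the number of minima with values in that interval. Integration in $s$ proves \eqref{in:J}.

Let $\chi_t(\xi)=t^{-3}\chi(\xi/t)$, where $\chi\in C_0^\infty(B_1)$ is radial and non-negative, with integral $1$. Let $H=|\cdot|^{-1}*\chi_t$. Then $\Delta H=-4\pi\chi_t$ and $H(\xi)\leq|\xi|^{-1}$, with equality for $|\xi|\geq t$. Since $|\nabla v_0|>t$, Lemma \ref{lem:null} and the area formula give
\[
\int_{B_{104}}H(\nabla v)\sigma_2[v]-4\pi\int\chi_t(\xi)J(\xi)\,\dd\xi=\int_{B_{104}}\frac{\sigma_2[v_0]}{|\nabla v_0|}.
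\]
Where $D^2v$ is positive definite, $\det D^2v\leq h^{-1}\sigma_2[v]$. So \eqref{in:J} and the area formula give
\[
-\int\chi_tJ\leq Ct\int\chi_t\,n\leq Cth^{-1}\int\chi_t(\nabla v)\sigma_2[v].
\]
Let $\eps\to0$. The gradients converge uniformly, and the Hessians converge boundedly almost everywhere. The contributions from outside $\cU$ cancel, and we are left with
\[
\int_{\cU}\frac{\sigma_2[w]}{|\nabla w|}\geq\int_{\cU}\frac{\sigma_2[w_0]}{|\nabla w_0|}-\frac{C}{t^2h}\int_{\cU\cap\{|\nabla w|\leq t\}}\sigma_2[w].
\]
By Lemma \ref{lem:upper}, the last term is $O(t^\beta h^{\beta-1})$. Let $t\to0$ with $h$ fixed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:removable}]
Split $\cU$ according to whether $|\nabla w|>4|k|$. On the remaining part, apply Lemma \ref{lem:upper} dyadically. With Lemmas \ref{lem:mass} and \ref{lem:morse}, this gives
\[
\frac{M}{2|k|}\leq\int_{\cU}\frac{\sigma_2[w]}{|\nabla w|}\leq\frac{M}{4|k|}+Ch^\beta.
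\]
Thus $M\leq Ch^\beta$. For small $h$ this contradicts the lower bound in Lemma \ref{lem:mass}, which does not depend on $h$.
\end{proof}

\appendix
\section{\texorpdfstring{$2$}{2}-convex functions}
Let $\cK$ be the set of symmetric $3\times3$ matrices with $\tr Q\geq(\tr Q^2)^{1/2}$, or equivalently with $\tr Q\geq0$ and $\sigma_2(Q)\geq0$. It is a closed convex cone that contains the non-negative matrices, and $\sigma_2$ vanishes on its boundary. On $\cK$ the trace is at least the largest eigenvalue, so the sum of the other two is non-negative.

A continuous function $v$ is \emph{$2$-convex} if $D^2\varphi(x)\in\cK$ whenever $\varphi$ is smooth and $v-\varphi$ has a local maximum at $x$. Equivalently, the mollifications of $v$ have Hessians in $\cK$; see \cite{TW}. The property is local. It is preserved by maxima, convex combinations, translations, addition of affine functions and locally uniform limits. Convex functions are $2$-convex, and $2$-convex functions are subharmonic.

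\begin{lemma}\label{lem:envelope}\sl
Let $\Theta$ be Lipschitz on $\R^3$, with $D^2\Theta\leq mI$ in the sense of distributions, and suppose that it has a $2$-convex minorant. Then it has a largest one, $w=P\Theta$. Moreover $w\in C^{1,1}$, $|D^2w|\leq m$, and $\sigma_2[w]=0$ almost everywhere on $\{w<\Theta\}$.
\end{lemma}
\begin{proof}
Let $w$ be the supremum of all $2$-convex minorants. If $v$ is one, so is $v(\cdot+z)-|z|\operatorname{Lip}\Theta$. Hence $w$ is Lipschitz. By Dini's theorem it is a locally uniform limit of finite maxima of minorants, and so it is $2$-convex.

The function $\frac12(w(\cdot+z)+w(\cdot-z))-\frac m2|z|^2$ is again a $2$-convex minorant, so it is at most $w$. Thus the mollifications of $w$ have Hessians at most $mI$. These Hessians lie in $\cK$, so they are also at least $-mI$.

Suppose that $w(x_0)<\Theta(x_0)$, and that $w$ has a second order Taylor polynomial $\tau$ at $x_0$ whose Hessian is in the interior of $\cK$. For small $\eps$ and then small $\rho$, replace $w$ in $B(x_0,\rho)$ by $\max(w,\tau+\eps\rho^2/2-\eps|x-x_0|^2)$. The result is a larger $2$-convex minorant, which is impossible.
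\end{proof}

\begin{lemma}\label{lem:null}\sl
Let $H\in C^\infty(\R^3)$, let $U$ be a ball, and let $v$ be smooth on $\overline U$. The integral
\[
\int_UH(\nabla v)\,\sigma_2[v]+(\Delta H)(\nabla v)\,(v-x\cdot\nabla v)\det D^2v
\]
depends only on the values of $v$ near $\partial U$.
\end{lemma}
\begin{proof}
Put $\xi=\nabla v$ and $z=v-x\cdot\xi$, so that $\dd z=-\sum x_i\,\dd\xi_i$. Let $\omega_1=\dd\xi_2\wedge\dd\xi_3$, and define $\omega_2,\omega_3$ cyclically. Then $\sum\dd x_i\wedge\omega_i=\sigma_2[v]\,\dd x$ and $\dd\xi_j\wedge\omega_i=\delta_{ij}\det D^2v\,\dd x$. The integrand is the exterior derivative of
\[
\sum_i\big(H(\xi)x_i+z\,\partial_iH(\xi)\big)\,\omega_i,
\]
because the two terms containing $x\cdot\nabla H$ cancel. Stokes' theorem finishes the proof.
\end{proof}

\end{document}
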